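\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Res}{Res}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SL}{\mathrm{SL}}
\setlist{nosep}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.3em}

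\title{Lehmer's Question for Nonintegral Eta Powers\\ and Noncongruence Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every complex number $k$ that is not an integer we prove that only finitely many coefficients of the $k$-th power of Euler's product vanish. The same holds for every nonzero modular form on $\SL_2(\ZZ)$ whose weight is not in $\frac12\ZZ$. For a modular form on an arbitrary subgroup of finite index, we divide the integers into finitely many residue classes. On each class the Fourier coefficients either are those of a congruence form or are nonzero outside a set of density zero. In particular, every lacunary modular form is a congruence form. The vanishing coefficients of a nonzero form of positive even weight on a nonarithmetic Hecke group also have density zero. For Ramanujan's function, finiteness and density zero are each equivalent to Lehmer's conjecture, which we do not prove. The main tool is a theorem of Skolem--Mahler--Lech type for $p$-adic series that are algebraic over the analytic functions on a larger disc. As an application, the cube is the only positive real power of Euler's product that gives a P\'olya frequency function.
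\end{abstract}

\section{Introduction}
\subsection{Vanishing coefficients and the finiteness theorem}
Put $q=e^{2\pi i\tau}$, $\Phi(q)=\prod_{n\ge1}(1-q^n)$ and $\eta(\tau)=q^{1/24}\Phi(q)$. For complex $k$ expand
\[
 \Phi(q)^k=\sum_{n\ge0}f_n(k)\,q^n .
\]
For any series $f=\sum a_nx^n$ we use the notation
\begin{equation}\label{eq:Z}
 \cZ(f)=\{n\ge0:\ a_n=0\},\qquad f_{\ell,M}=\sum_{n\equiv\ell\ (\mathrm{mod}\ M)}a_nx^n .
\end{equation}
The set $\cZ(\Phi^k)$ enters Raghava's study of Lambert series quotients \cite{Rag} twice. Its complement indexes the nodes at which the quotient interpolates a fractional power. That complement must also be sparse if the sampling kernel is to be totally positive.

For $k=24$ we have $f_{n-1}(24)=\tau(n)$, and Lehmer \cite{Lehmer} asked whether $\cZ(\Phi^{24})$ is empty. Since $\tau$ is multiplicative, a single zero produces a set of zeros of positive density. Lehmer's conjecture is therefore equivalent to the finiteness of $\cZ(\Phi^{24})$, and also to the statement that this set has density zero. We prove statements of these two kinds in three settings without a theory of Hecke eigenforms: weights outside $\frac12\ZZ$, noncongruence subgroups, and nonarithmetic Hecke groups.

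\paragraph{Finiteness for nonintegral powers.}
For every $k\in\CC\setminus\ZZ$,
\[
 f_n(k)\ne0\qquad\text{for all sufficiently large } n .
\]
More generally, a nonzero modular form on $\SL_2(\ZZ)$ of real weight $\kappa\notin\frac12\ZZ$, with any multiplier system, has only finitely many vanishing Fourier coefficients (Theorem~\ref{thm:finite} and Corollary~\ref{cor:levelone}). Exceptions do occur, since
\[
 120f_5(k)=-k(k-3)(k-6)(k^2-21k+8).
\]
It follows that the characterization of the cube in \cite[Proposition~9.2]{Rag} holds among all positive real exponents (Proposition~\ref{prop:PF}).

\subsection{Noncongruence subgroups and Hecke groups}
Let $f=\sum a_nq^{n/N}$ be a modular form of integral or half-integral weight on any subgroup of finite index in $\SL_2(\ZZ)$. Our main result, Theorem~\ref{thm:main}, gives a modulus $M$ such that every residue class $\ell$ modulo $M$ satisfies one of the following.
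\begin{enumerate}
\item The series $f_{\ell,M}$ is a modular form on a congruence subgroup.
\item We have $a_n\ne0$ for all $n\equiv\ell\pmod M$ outside a set of density zero.
\end{enumerate}
If the coefficients are algebraic and (i) fails, the conclusion is stronger. There are a $p$-adic absolute value and a number $\lambda>1$ such that
\begin{equation}\label{eq:growth}
 |a_n|_p^{1/n}\longrightarrow\lambda
\end{equation}
as $n\to\infty$ in the class, outside a set of density zero. Thus almost every coefficient in the class has an exponentially large denominator.

Up to a set of density zero, this reduces the vanishing problem for all subgroups of finite index to the congruence case. In particular a lacunary form, that is, one whose nonzero coefficients have density zero, is always a congruence form. If a cusp form is orthogonal to all congruence cusp forms, its vanishing coefficients make up finitely many residue classes and a set of density zero (Corollary~\ref{cor:lacunary}).

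The Hecke group $G_m$ is nonarithmetic for $m=5$ and $m\ge7$. Let $f$ be a nonzero form of positive even weight on such a group, and let $p>m$ be a prime with $p\not\equiv\pm1\pmod m$. Theorem~\ref{thm:hecke} shows that all but finitely many elements of $\cZ(f)$ are divisible by $p$. Hence $\cZ(f)$ has density zero and contains only finitely many prime powers.

All three proofs use a prime at which the Fourier expansion has unbounded denominators. They give no information about congruence forms, and in particular none about $\tau(n)$.

\subsection{Relation to earlier work}
For congruence forms of integral weight, Serre characterized lacunarity and determined the lacunary even powers of $\eta$ \cite{Serre81,Serre85}. Bounds for the number of primes with $\tau(p)=0$ come from Galois representations and the Chebotarev density theorem \cite{Serre81,TZ}. These methods need Hecke eigenforms. The analytic arguments that work for all groups and weights, such as those of \cite{KKP}, apply to $\eta^3$ as well. They cannot produce more than a constant times $\sqrt X$ nonzero coefficients up to $X$.

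Up to the sign of the variable, the $f_n(k)$ are the D'Arcais polynomials. Their zeros have been studied numerically \cite{HNW} and bounded in size \cite{HN}. Particular families of algebraic integers, such as roots of unity of order at least three, have been excluded by congruences \cite{HLN}. We know of no earlier finiteness statement for all nonintegral $k$.

Atkin and Swinnerton-Dyer \cite{ASD} observed unbounded denominators in noncongruence forms. Calegari, Dimitrov and Tang \cite{CDT} proved that they always occur. We use their theorem, and \eqref{eq:growth} sharpens it to a statement about almost every coefficient in a residue class. For Hecke groups, the role of the primes $p\not\equiv\pm1\pmod m$ in the denominators is known \cite{MS}.

Sections~\ref{sec:powers} and~\ref{sec:hecke} follow Skolem's method of $p$-adic interpolation; see \cite{Lech}, and \cite{BBY} for certain recurrences with polynomial coefficients. For general recurrences with polynomial coefficients, B\'ezivin \cite{Bez} and Methfessel \cite{Met} described the zero set up to a set of density zero. Fourier coefficients of modular forms do not in general satisfy such a recurrence. We construct recurrences that hold with exponentially small $p$-adic error and apply to them the dimension argument of Bell, Ghioca and Tucker \cite{BGT}. The construction combines overconvergent functions on curves \cite{MW} with the algebraic Mellin transform \cite{LS}. Letting the exponent in twisted cohomology vary $p$-adically is an idea of Dwork \cite{DworkB}.

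\subsection{Background and notation}
Absolute values on $\CC_p$ satisfy $|p|=1/p$. The letter $K$ denotes a finite extension of $\QQ_p$, with ring of integers $\oo$, uniformizer $\varpi$ and residue field $\FF$. We enlarge $K$ when necessary. For $\nu\in\CC_p$ let $d(\nu)$ be the distance from $\nu$ to $\ZZ_p$. Then
\begin{equation}\label{eq:binom}
 \left|\binom\nu l\right|\le\bigl(\max(1,|\nu|)\,p^{1/(p-1)}\bigr)^l,\qquad
 \left|\binom\nu l\right|\le p^{\,l/(p^s(p-1))}\quad\text{if } d(\nu)\le p^{-s},
\end{equation}
where $s\ge1$ is an integer. The second bound holds because $\nu(\nu-1)\cdots(\nu-l+1)$ has valuation at least $\sum_{i=1}^s\lfloor l/p^i\rfloor$. Besides standard facts about curves and modular forms, we use three results.
\begin{itemize}[leftmargin=2.8em]
\item[(F1)] Let $U$ be a closed disc in $\CC_p$ from which finitely many open discs have been removed, all radii being powers of $p$. A uniform limit on $U$ of rational functions without poles in $U$ either vanishes identically or has finitely many zeros \cite[Section~2.2]{FvdP}.
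\item[(F2)] For $r>0$, the completion of $K(x)$ under $|\sum c_nx^n|_r=\max|c_n|r^n$ has no proper finite extension with the same value group and the same residue field. This is a case of the generalized stability theorem \cite{Kuh,Tem}.
\item[(F3)] A modular form of integral weight on a subgroup of finite index in $\SL_2(\ZZ)$, meromorphic at the cusps and with algebraic integer Fourier coefficients at infinity, is modular on a congruence subgroup \cite{CDT}.
\end{itemize}

\section{Nonintegral powers of Euler's product}\label{sec:powers}

Let $k\notin\ZZ$ and $u=\sum_{j\ge0}u_jq^j$. Dividing the coefficients of $(1-q)^k$ by the $n$-th one gives
\begin{equation}\label{eq:ratio}
 [q^n]\,(1-q)^ku=(-1)^n\binom kn\sum_{j\ge0}u_jB_j(n,k),\qquad
 B_j(\nu,k)=\prod_{i=1}^j\frac{\nu-i+1}{\nu-k-i}.
\end{equation}
The terms with $j>n$ are zero, and $\binom kn\ne0$. We shall regard the sum as a $p$-adic function of $n$.

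\begin{lemma}\label{lem:skolem}
Let $g\in1-q+q^2\ZZ[[q]]$, and let $h\in K[[q]]$ be nonzero with bounded coefficients. Let $k\in K$ and $\delta\ge1$ satisfy $|k-i|=\delta$ for all $i\in\ZZ$.
\begin{enumerate}
\item Suppose that $p>2$ or $\delta>1$. If $\cZ(hg^k)$ contains infinitely many members of a residue class modulo $p$, it contains all its nonnegative members.
\item If $\delta>p^{1/(p-1)}$, then $\cZ(hg^k)$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:ratio} to $u=h\,(g/(1-q))^k$. Since $g/(1-q)\in1+q^2\ZZ[[q]]$, only binomial coefficients $\binom kl$ with $l\le j/2$ contribute to $u_j$. By \eqref{eq:binom},
\[
 |u_j|\le C\bigl(\delta\,p^{1/(p-1)}\bigr)^{j/2}.
\]

(i) On a disc $|\nu-\ell|\le1/p$ with $\ell\in\ZZ$, the denominator of $B_j(\nu,k)$ has absolute value $\delta^j$. The numerator has absolute value at most $p^{-\lfloor j/p\rfloor}$. Hence
\[
 |u_jB_j(\nu,k)|\le Cp\,\bigl(\delta^{-1/2}p^{1/(2p-2)-1/p}\bigr)^j,
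\]
which tends to zero under either hypothesis. So $\sum_ju_jB_j(\nu,k)$ converges uniformly on the disc, and (F1) applies.

(ii) Now $|k|=\delta>1$, so $|B_j(\nu,k)|\le\delta^{-j}$ on the whole disc $|\nu|\le1$. The sum converges uniformly there. It is not identically zero, because $hg^k\ne0$.
\end{proof}

\begin{theorem}\label{thm:finite}
Let $g\in1-q+q^2\ZZ[[q]]$, let $h\ne0$ be a finite complex linear combination of series in $\ZZ[[q]]$, and let $k\in\CC\setminus\ZZ$. Then only finitely many coefficients of $hg^k$ vanish. In particular $\cZ(\Phi^k)$ is finite.
\end{theorem}

\begin{proof}
The coefficients lie in a finitely generated extension of $\QQ(k)$. Since $\QQ_p$ has infinite transcendence degree, every embedding of $\QQ(k)$ in $\overline\QQ_p$ extends to this field. The image lies in some $K$, and $h$ becomes a bounded series. We distinguish three cases.

\emph{Case 1: $k$ is transcendental, or rational with $2k\notin\ZZ$.} A transcendental $k$ can be sent to an element of $\QQ_3$ of absolute value $3$. For rational $k$, take an odd prime $p$ dividing the denominator, or take $p=2$ if the denominator is divisible by $4$. In each case $|k|>p^{1/(p-1)}$, and Lemma~\ref{lem:skolem}(ii) applies.

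\emph{Case 2: $k$ is algebraic and irrational.} A transitive permutation group of degree at least two contains an element without fixed points. By Chebotarev's theorem there are two distinct odd primes $p,p'$ at which the monic minimal polynomial of $k$ is integral and has no root in the prime field. At both primes $|k-i|=1$ for all $i\in\ZZ$. Suppose that $\cZ(hg^k)$ is infinite. By Lemma~\ref{lem:skolem}(i) it contains a whole class modulo $p$. This class meets every class modulo $p'$ in an infinite set. The same lemma at $p'$ gives $hg^k=0$, a contradiction.

\emph{Case 3: $2k$ is an odd integer.} Take $p=2$ and $\delta=2$. If $\cZ(hg^k)$ is infinite, Lemma~\ref{lem:skolem}(i) shows that $hg^k$ is even or odd. Then
\[
 w=\bigl(g(-q)/g(q)\bigr)^k=\pm h(q)/h(-q)
\]
lies in the fraction field of $\oo[[q]]$, and $w^2\in1+2q\ZZ[[q]]$. The ring $\oo[[q]]$ is integrally closed, so it contains $w$. The reduction of $w$ in $\FF[[q]]$ has square $1$ and therefore equals $1$. But the coefficient of $q$ in $w$ is the odd integer $2k$.
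\end{proof}

\begin{corollary}\label{cor:levelone}
Let $f=q^\alpha\sum_{n\ge0}a_nq^n$ be a nonzero holomorphic modular form on $\SL_2(\ZZ)$ of real weight $\kappa\notin\frac12\ZZ$, with any multiplier system. Then $a_n\ne0$ for all sufficiently large $n$.
\end{corollary}

\begin{proof}
The function $f/\eta^{2\kappa}$ transforms by a character of $\SL_2(\ZZ)$. Every such character is a power of the character of $\eta^2$, which has order $12$. For a suitable large integer $m$, the function $h=f\eta^{2m-2\kappa}$ is therefore a modular form of weight $m$ with trivial character. It is a polynomial in $E_4$ and $E_6$. Apply Theorem~\ref{thm:finite} with $g=\Phi$ and $k=2\kappa-2m$.
\end{proof}

\section{Nonarithmetic Hecke groups}\label{sec:hecke}

The group $G_m$ is generated by $\tau\mapsto-1/\tau$ and $\tau\mapsto\tau+\lambda_m$, where $\lambda_m=2\cos(\pi/m)$. We recall its uniformization \cite{Lehner,Raleigh}. Put $\alpha=\frac14-\frac1{2m}$, $\beta=\frac14+\frac1{2m}$, and define $F=\sum F_nz^n$ and $G=\sum G_nz^n$ by
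\[
 F_n=\frac{(\alpha)_n(\beta)_n}{n!^2},\qquad
 G_n=F_n\sum_{i=0}^{n-1}\Bigl(\frac1{\alpha+i}+\frac1{\beta+i}-\frac2{1+i}\Bigr).
\]
Let $z$ be the Hauptmodul with the values $0,1,\infty$ at the cusp and at the elliptic points of orders $2$ and $m$. Then $x=z\exp(G/F)$ is a nonzero constant multiple of $e^{2\pi i\tau/\lambda_m}$. The Wronskian of the hypergeometric equation gives
\begin{equation}\label{eq:wronskian}
 \frac zx\,\frac{dx}{dz}=\frac1{F^2\sqrt{1-z}}=1+\sum_{n\ge1}c_nz^n .
\end{equation}
Define rational numbers $e_i$ by $x/z=\prod_{i\ge1}(1-z^i)^{-e_i}$, so that $c_n=\sum_{i\mid n}ie_i$. The following computation is the first case of a congruence of Dwork; compare \cite{MS}.

\begin{lemma}\label{lem:ep}
Let $p>m$ be a prime with $p\not\equiv\pm1\pmod m$. Then $F\in\ZZ_p[[z]]$, all $ie_i$ lie in $\ZZ_p$, and $|e_p|=p$.
\end{lemma}

\begin{proof}
We have $F_n=\binom{-\alpha}n\binom{-\beta}n\in\ZZ_p$. So the $c_n$ lie in $\ZZ_p$ by \eqref{eq:wronskian}, and the $ie_i$ do by M\"obius inversion.

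Exactly one factor of $(\alpha)_p$ is divisible by $p$; call it $p\alpha'$. Define $\beta'$ in the same way. Then $F_p/(\alpha'\beta')\equiv1\pmod p$. Since $G_n\in\ZZ_p$ for $n<p$ and $c_p/p=[z^p](G/F)$, we obtain
\[
 c_p\equiv pG_p\equiv\alpha'+\beta'-2\alpha'\beta'\pmod p,\qquad c_1=\alpha+\beta-2\alpha\beta=\frac38+\frac1{2m^2}.
\]
The numbers $\alpha',\beta'$ lie in $(0,1)\cap\frac1{4m}\ZZ$. From $\alpha+\beta=\frac12$ and $\beta-\alpha=\frac1m$ it follows that $\alpha'+\beta'\in\{\frac12,\frac32\}$ and $\beta'-\alpha'=t/m$, where $-m<t<m$ is an integer with $pt\equiv1\pmod m$. Hence
\[
 pe_p=c_p-c_1\equiv\frac{t^2-1}{2m^2}\pmod p .
\]
Here $t\ne\pm1$ and $p>m$, so the right side is a unit.
\end{proof}

\begin{theorem}\label{thm:hecke}
Let $m=5$ or $m\ge7$, and let $f\ne0$ be a holomorphic modular form of positive even weight on $G_m$, expanded in powers of $e^{2\pi i\tau/\lambda_m}$. For every prime $p>m$ with $p\not\equiv\pm1\pmod m$, all but finitely many elements of $\cZ(f)$ are divisible by $p$. Consequently $\cZ(f)$ has density zero and contains only finitely many prime powers.
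\end{theorem}

\begin{proof}
Write $f=\sum a_nx^n$; this rescaling does not change $\cZ(f)$. If the weight is $2\kappa$, then $f\,(dx/x)^\kappa=\rho(z)(dz/z)^\kappa$ with $\rho\in\CC[z,(1-z)^{-1}]$. Embed the field generated by the coefficients of $\rho$ in some $K$. By \eqref{eq:wronskian}, $f\,dx/x=h(z)\,dz/z$ with $h\in K[[z]]$ bounded. Therefore
\[
 a_n=\Res\frac{f\,dx}{x^{n+1}}=[z^n]\,h(z)\prod_{i\ge1}(1-z^i)^{ne_i}.
\]
Fix $0<\ell<p$. For $|\mu|\le1$ put $\nu=\ell+p\mu$ and $k=\nu e_p$, so that $|k|=p$. Write
\[
 h(z)\prod_{i\ne p}(1-z^i)^{\nu e_i}=\sum_{j\ge0}u_j(\mu)z^j .
\]
The $u_j$ are polynomials in $\mu$. We claim that $|\binom{\nu e_i}l|\le p^{il/(2p-2)}$ for $i\ne p$. If $p\nmid i$, this follows from \eqref{eq:binom} with $s=1$. If $i$ has valuation $v\ge1$, the first bound in \eqref{eq:binom} gives the exponent $l(v+\frac1{p-1})$. This is at most $il/(2p-2)$, because $i\ge\max(2p,p^v)$ and $p\ge7$. Thus $|u_j(\mu)|\le Cp^{j/(2p-2)}$.

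For integers $\mu\ge0$, formula \eqref{eq:ratio} in the variable $z^p$ gives
\[
 a_{\ell+p\mu}=(-1)^\mu\binom k\mu\sum_{j\ge0}u_{\ell+pj}(\mu)\,B_j(\mu,k).
\]
Since $|B_j(\mu,k)|\le p^{-j}$ and $p/(2p-2)<1$, the sum converges uniformly on $|\mu|\le1$. By (F1), the class $\ell$ modulo $p$ either lies in $\cZ(f)$ or meets it in a finite set.

Suppose that the first case occurs. Since $f$ is not constant, $a_{n_0}\ne0$ for some $n_0\ge1$. There are infinitely many primes as in the statement, because $(\ZZ/m\ZZ)^\times$ has more than two elements. Choose such a prime $p'>\max(p,n_0)$. The class of $n_0$ modulo $p'$ meets $\cZ(f)$ in an infinite set, so it lies in $\cZ(f)$. This is a contradiction. The last two assertions follow by using several primes $p$.
\end{proof}

\section{Radii of convergence of algebraic series}\label{sec:radii}

A general noncongruence form has no factor $(1-q)^k$ to divide out. In Sections~\ref{sec:radii} to~\ref{sec:density} we use only that it satisfies an algebraic equation over the $p$-adic unit disc.

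All power series in these sections have coefficients in some finite extension of $\QQ_p$. For $f=\sum a_nx^n$ let $R(f)$ be the radius of convergence, and put $|f|_r=\sup|a_n|r^n$. This norm is multiplicative on the series for which it is finite, being the limit of $|\cdot|_\rho$ as $\rho\uparrow r$.

We call $f$ \emph{admissible} if $R(f)>0$ and $f$ is a root of a monic polynomial whose coefficients $c_i$ are power series with $R(c_i)\ge1$. Admissible series form a ring that is stable under $x\mapsto\zeta x$ for roots of unity $\zeta$. So the series
\begin{equation}\label{eq:section}
 f_{\ell,M}(x)=\frac1M\sum_{\zeta^M=1}\zeta^{-\ell}f(\zeta x)
\end{equation}
are admissible together with $f$. The monic equation gives
\begin{equation}\label{eq:bounded}
 |f|_\rho\le\max\bigl(1,\max_i|c_i|_\rho\bigr)\qquad\bigl(\rho<\min(1,R(f))\bigr).
\end{equation}
In particular $|f|_r$ is finite if $r=R(f)<1$.

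\begin{lemma}\label{lem:finiteradii}
If $f$ is admissible, the numbers $R(f_{\ell,M})$, for all $\ell$ and $M$, take only finitely many values less than $1$.
\end{lemma}

\begin{proof}
For $0<\rho<1$ let $\mathcal F_\rho$ be the fraction field of the ring of series with radius greater than $\rho$. For $g$ algebraic over $\mathcal F_\rho$ let $T_\rho g$ be the mean of its conjugates. This normalized trace is linear and commutes with $x\mapsto\zeta x$. An admissible element of $\mathcal F_\rho$ has no poles on a disc of radius slightly larger than $\rho$, by its monic equation. So an admissible $g$ has $R(g)>\rho$ if and only if $T_\rho g=g$. By \eqref{eq:section},
\[
 R(f_{\ell,M})>\rho\quad\Longleftrightarrow\quad (T_\rho f)_{\ell,M}=f_{\ell,M}.
\]
The fields $\mathcal F_\rho$ decrease as $\rho$ increases, and the degree of $f$ over them is bounded. Hence $(0,1)$ is a union of finitely many intervals on which the minimal polynomial of $f$, and with it $T_\rho f$, is constant. Every $R(f_{\ell,M})<1$ is an endpoint of one of them.
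\end{proof}

We shall use Newton's method twice, in the following form.

\begin{lemma}\label{lem:newton}
Let $B$ be a subalgebra of a commutative ultrametric Banach $K$-algebra $(B',|\cdot|)$. Let $\|\cdot\|_t$, $t>0$, be ultrametric algebra norms on $B$ that decrease to $|\cdot|$ as $t\downarrow0$, and let $B_t$ be the completions. Let $Q\in B_{t_0}[Y]$, and let $u\in B'$ be a root of $Q$ with $Q'(u)$ invertible. If $u$ and $Q'(u)^{-1}$ are close enough to elements of $B$, then $u$ lies in the image of $B_t$ for some $t>0$. The required closeness depends only on $u$ and on the image of $Q$ in $B'[Y]$.
\end{lemma}

\begin{proof}
Let $u_0,v_0\in B$ be the approximations, and put $\Psi(Y)=Y-v_0Q(u_0+Y)=\sum\Psi_iY^i$. As the approximations improve, $|\Psi_0|$ and $|\Psi_1|$ tend to zero and the other $|\Psi_i|$ stay bounded. So for a small $\epsilon>0$ we have $|u-u_0|\le\epsilon$ and $|\Psi_i|\epsilon^i<\epsilon$ for all $i$. Then $\Psi$ contracts the ball of radius $\epsilon$ in $B'$, and its unique fixed point there is $u-u_0$. The finitely many strict inequalities remain true for $\|\cdot\|_t$ when $t$ is small. So $\Psi$ has a fixed point in the corresponding ball of $B_t$, and this point maps to $u-u_0$.
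\end{proof}

Part (i) of the next lemma is a one-variable form of the continuation theorem of \cite{BDR}.

\begin{lemma}\label{lem:boundary}
Let $f=\sum a_nx^n$ be admissible with $r=R(f)<1$.
\begin{enumerate}
\item The sequence $|a_n|r^n$ does not tend to zero.
\item There are $C_0\ge1$ and $c_0>0$ such that $\max_{n\le m\le C_0n}|a_m|r^m\ge c_0$ for all large $n$.
\item The radius $r$ is a rational power of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
A suitable derivative $P(Y)$ of the monic polynomial satisfies $P(f)=0$ and $P'(f)\ne0$.

(i) Suppose that $f$ lies in the completion $B'$ of $B=K[x]$ under $|\cdot|_r$. By Weierstrass preparation, $P'(f)$ is a unit of $B'$ times a polynomial $W$ whose zeros lie in $|x|\le r$. By division, $f=f_0+W^2u$ with $f_0\in K[x]$ and $u\in B'$. Taylor's formula at $f$ shows that $W^3$ divides $P(f_0)$ and $W$ divides $P'(f_0)$. Hence the coefficients of
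\[
 Q(Y)=W^{-3}P(f_0+W^2Y)
\]
converge on $|x|<1$. Moreover $Q(u)=0$, and $Q'(u)=P'(f)/W$ is a unit. Lemma~\ref{lem:newton} with $\|\cdot\|_t=|\cdot|_{re^t}$ gives $R(u)>r$. So $R(f)>r$, a contradiction.

(ii) Let $g_n=\sum_{m<n}a_mx^m$ and $C_0=1+\deg P$. We have $P(g_n)=(g_n-f)S_n$, where $|S_n|_r$ is bounded and $S_n\equiv P'(f)\pmod{x^n}$. For large $n$ the congruence bounds $|S_n|_r$ away from zero, and (i) does the same for $|g_n-f|_r$. So $|P(g_n)|_r$ is bounded away from zero. The terms of $P(g_n)$ of degree greater than $C_0n$ have norm $o(1)$, because they involve only terms of degree greater than $n$ in the coefficients of $P$. The other terms have norm at most $|S_n|_r\max_{n\le m\le C_0n}|a_m|r^m$.

(iii) Suppose that $r\notin p^{\QQ}$. Let $g\in K[x,f]$ be nonzero, with monic equation $\sum c_ig^i=0$. For every $\rho<r$ two nonzero terms of this equation have the same norm $|\cdot|_\rho$. Just below $r$, each $\log|c_i|_\rho$ with $c_i\ne0$ is affine in $\log\rho$. So the graph of the continuous function $\log|g|_\rho$ lies on finitely many lines, and this function too is affine just below $r$. Thus $|g|_r$ is attained by a term $cx^n$ of $g$. The same applies to $g-cx^n$. Nonzero terms of different degrees have different norms, so
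\begin{equation}\label{eq:dominant}
 |g-cx^n|_r<|g|_r .
\end{equation}
Work in the completed fraction field of the series with $|\cdot|_r<\infty$. The closure $E$ of $K[x,1/x]$ is a field, since each nonzero element has a single dominant term. It is the completion of $K(x)$, and $f$ is algebraic over it. The ring $K[x,1/x,f]$ is dense in $E(f)$, so \eqref{eq:dominant} shows that $E(f)$ and $E$ have the same value group and residue field. By (F2), $f\in E$. Then $f$ is a limit of Laurent polynomials, contrary to (i).
\end{proof}

\section{A curve at the boundary of the disc of convergence}\label{sec:curve}

By Lemma~\ref{lem:boundary}(iii) we can enlarge $K$ and rescale $x$ so that $f$ has radius $1$. In this section, therefore, $f\in K[[x]]$ has bounded coefficients and is a simple root of a polynomial $P$ whose coefficients have radius greater than $1$. We write $|\cdot|$ for $|\cdot|_1$.

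\begin{proposition}\label{prop:curve}
After a finite extension of $K$ there are a smooth projective curve $\cC$ over $\oo$ with geometrically connected fibres, and a sum $D=\sum\xi_i$ of disjoint sections $\xi_0,\xi_1,\dots$, with the following properties. Put $A=\cO(\cC\setminus D)$ and $B=A\otimes K$.
\begin{enumerate}
\item There is a unit $x$ of $A$ that is a local parameter along $\xi_0$. Expansion along $\xi_0$ embeds $A$ in $\oo((x))$.
\item There are $C,c>0$ such that for every large $J$ some $f_J\in B$ has poles of order at most $J$ and satisfies $|f-f_J|\le Ce^{-2cJ}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the special fibre.} The completion $\mathcal E$ of $\oo((x))\otimes K$ is a discretely valued field with uniformizer $\varpi$ and residue field $\FF((x))$. Let $E$ be the closure of $K(x)$ in $\mathcal E$. The field $L=E(f)$ is finite over $E$. Its residue field $\bar L$ is a finite extension of $\FF(x)$ inside $\FF((x))$. Since $x$ is not a $p$-th power there, this extension is separable. So $\bar L$ is the function field of a smooth projective geometrically connected curve $\bar\cC$ over $\FF$, with a rational point $\bar\xi_0$ at which $x$ is a local parameter. After enlarging $K$, the divisor of $x$ is $\sum e_i\bar\xi_i$ with rational points $\bar\xi_i$. Put $\bar D=\sum\bar\xi_i$.

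\emph{Step 2: lifting.} We lift the pointed curve together with a function whose divisor is $\sum e_i\xi_i$. Suppose that this has been done modulo $\varpi^n$. The pointed curve lifts modulo $\varpi^{n+1}$. The function $x$, viewed as a trivialization of $\cO(-\sum e_i\xi_i)$, lifts locally. The ratios of the local lifts define an obstruction in $H^1(\bar\cC,\cO)$. If the lifted curve is reglued by a cocycle $\partial$ of vector fields vanishing on $\bar D$, the obstruction changes by the class of $\partial x/x$. The map
\[
 T_{\bar\cC}(-\bar D)\longrightarrow\cO_{\bar\cC},\qquad\partial\longmapsto\partial x/x,
\]
is nonzero because $dx\ne0$. Its cokernel has finite support, so it is surjective on $H^1$. The obstruction can therefore be removed. Grothendieck's existence theorem now gives $\cC$, $D$ and $x$. Since $e_0=1$, this proves (i). Property (i) is preserved when we add further disjoint sections to $D$; for these we put $e_i=0$.

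\emph{Step 3: approximation.} By Hensel's lemma, $L=E(y)$ for a lift $y$ of a primitive element of $\bar L$, and this $y$ lies in the closure of $K(\cC)$ in $\mathcal E$. So $L$ lies in that closure. An element of the closure of norm at most one reduces to a rational function on $\bar\cC$. This function lifts to $A$ once we have enlarged $K$ and added sections through its poles. By repeating the procedure finitely often we approximate $f$ and $1/P'(f)$ by elements of $B$ as closely as Lemma~\ref{lem:newton} requires. From now on $D$ is fixed.

Choose local parameters $t_i$ along $\xi_i$, with $t_0=x$. Each $g\in B$ has expansions $\sum_jg_{i,j}t_i^j$. Since $A/\varpi A$ embeds in every $\FF((t_i))$, we have $\sup_j|g_{i,j}|=|g|$ for every $i$. The algebra norms
\[
 \|g\|_t=\sup_{i,j}|g_{i,j}|\,e^{t\max(0,-j)}
\]
decrease to $|\cdot|$ as $t\downarrow0$. The coefficients of $P$ converge in $B_t$ for small $t$. By Lemma~\ref{lem:newton} there are $t,C>0$ such that $f$ is a limit in $\mathcal E$ of elements $g\in B$ with $\|g\|_t\le C$.

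Fix $j_0\ge1$ with $H^1(\cC,\cO(j_0D))=0$. For each $i$ and each $j>j_0$ there is $\phi_{i,j}\in A$ whose only polar term of order greater than $j_0$, along all the sections, is $t_i^{-j}$. For $J\ge j_0$ choose $g$ as above with $|f-g|\le e^{-tJ}$, and put
\[
 f_J=g-\sum_i\sum_{j>J}g_{i,-j}\,\phi_{i,j}.
\]
This proves (ii) with $2c=t$.
\end{proof}

Let $\Omega$ be the space of regular differentials on the generic fibre of $\cC\setminus D$. Let $\Omega_L$ be the subspace of those with poles of order at most $L+1$. As for functions, the supremum $|\omega|$ of the coefficients of $\omega\in\Omega$ along $\xi_i$ does not depend on $i$. Put
\[
 a_n(\omega)=\Res_{\xi_0}x^{-n}\omega,\qquad\text{so that}\quad|a_n(\omega)|\le|\omega| .
\]
For an indeterminate $\nu$ define
\[
 \nabla u=du-\nu u\,\frac{dx}x,\qquad H=\bigl(\Omega\otimes K(\nu)\bigr)\big/\nabla\bigl(B\otimes K(\nu)\bigr).
\]
We say that $\omega\in\Omega_L$ has \emph{type} $(J,L)$, where $J\le L$, if its poles along the sections with $e_i<0$ have order at most $J+1$. Put
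\begin{equation}\label{eq:Q}
 Q_{J,L}(\nu)=\prod_{e_i<0}\prod_{j=1}^J(j+e_i\nu)\;\prod_{e_i>0}\prod_{j=1}^L(j+e_i\nu).
\end{equation}
This polynomial has no zero at an integer $n>J$.

\begin{proposition}\label{prop:reduce}
The space $H$ has finite dimension $N$ over $K(\nu)$. There are a $K$-linear map $\omega\mapsto V_\omega$ from $\Omega$ to $K(\nu)^N$, a nonzero polynomial $b\in K[\nu]$, a bounded sequence $y_n\in K^N$ and a constant $C$ with the following properties for $L\ge1$.
\begin{enumerate}
\item If $\omega$ has type $(J,L)$, the entries of $Q_{J,L}V_\omega$ are polynomials of degree at most $CL$, and
\[
 b(n)\,a_n(\omega)=V_\omega(n)\cdot y_n\qquad(n\in\ZZ,\ n>J).
\]
\item If $\omega\in\Omega_L$, $s\ge1$ and $0<d(\nu)\le p^{-s}$, then
\[
 |V_\omega(\nu)|\le CL\,d(\nu)^{-1}p^{L/p^s}|\omega| .
\]
\item For each $M\in\ZZ$ there is $T_M\in\mathrm{GL}_N(K(\nu))$ with $V_{x^{-M}\omega}(\nu)=T_M(\nu)V_\omega(\nu+M)$ for all $\omega$.
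\end{enumerate}
\end{proposition}

\begin{proof}
Along $\xi_i$ the function $x$ is a constant times $t_i^{e_i}w_i$, with $w_i\in1+t_i\oo[[t_i]]$. Therefore
\[
 \nabla\bigl(w_i^\nu t_i^{-j}\bigr)=-(j+e_i\nu)\,w_i^\nu t_i^{-j}\,\frac{dt_i}{t_i}.
\]
For $\omega\in\Omega_L$ write $w_i^{-\nu}\omega=\sum_{j\le L}b_{i,j}(\nu)t_i^{-j}\,dt_i/t_i$, and put
\[
 -w_i^\nu\sum_{j_0<j\le L}\frac{b_{i,j}(\nu)}{j+e_i\nu}\,t_i^{-j}=\sum_{j\le L}u_{i,j}(\nu)t_i^{-j},\qquad
 u=\sum_i\sum_{j>j_0}u_{i,j}(\nu)\,\phi_{i,j}.
\]
Then $\omega-\nabla u\in\Omega_{j_0}\otimes K(\nu)$. So the finite-dimensional space $\Omega_{j_0}$ spans $H$. Choose $\eta_1,\dots,\eta_N\in\Omega_{j_0}$ whose classes form a basis. Choose $b\ne0$ such that
\[
 b\,\Omega_{j_0}\subset K[\nu]\eta_1+\dots+K[\nu]\eta_N+\nabla\bigl(B\otimes K[\nu]\bigr).
\]
Let $V_\omega$ be the coordinate vector of the class of $b\omega$, and let $y_n=(a_n(\eta_1),\dots,a_n(\eta_N))$. The vector $V_\omega$ arises from $\omega-\nabla u$ through a fixed matrix of polynomials.

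The coefficient of $t_i^l$ in $w_i^{\pm\nu}$ is an $\oo$-linear combination of the $\binom{\pm\nu}{l'}$ with $l'\le l$. In each term of $u_{i,j}$, $j>j_0$, the indices $l$ taken from $w_i^\nu$ and $w_i^{-\nu}$ add up to at most $L$. This gives the assertion on denominators and degrees in (i). For $n>J$ we can specialize $\nu=n$. Then $x^{-n}\nabla g=d(x^{-n}g)$ has residue zero for every $g\in B$, which gives the identity in (i).

Let $0<d(\nu)\le p^{-s}$. The distance from $\nu$ to $\QQ_p$ is also $d(\nu)$. So $|j+e_i\nu|\ge|e_i|\,d(\nu)$ if $e_i\ne0$, while $|j|\ge1/L$ covers the case $e_i=0$. Together with \eqref{eq:binom} and $|\nabla u|\le|u|$ this proves (ii).

Finally, the substitution $\nu\mapsto\nu+M$ followed by multiplication by $x^{-M}$ commutes with $\nabla$. It therefore induces a semilinear bijection of $H$. In coordinates this is (iii).
\end{proof}

\section{The density of small coefficients}\label{sec:density}

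The estimate in Proposition~\ref{prop:reduce}(ii) holds away from $\ZZ_p$, whereas the coefficients are read off at integers. The next lemma connects the two. For $n\in\ZZ$ and $s\ge1$ let $\|\cdot\|_{n,s}$ be the supremum over the infinite set
\begin{equation}\label{eq:circle}
 \{\nu\in\CC_p:\ |\nu-n|=d(\nu)=p^{-s}\}.
\end{equation}
It depends only on $s$ and on $n$ modulo $p^s$.

\begin{lemma}\label{lem:transfer}
Let $\rho\in K(\nu)$ be nonzero, and suppose that $Q_{J,L}^{N+1}\rho$ is a polynomial. Let $1\le J<X$. The implied constants below depend only on $p$, $N$ and the $e_i$.
\begin{enumerate}
\item For every integer $n\in[X,2X]$,
\[
 \log|\rho(n)|\le\log\|\rho\|_{n,s}+O\bigl(Lp^{-s}+\log(L+X)\bigr).
\]
\item Suppose that a nonempty set $Z$ of integers in $[X,2X]$ has at least twice as many elements as $\rho$ has zeros, counted with multiplicity. Then some $n\in Z$ satisfies
\[
 \log|\rho(n)|\ge\log\|\rho\|_{n,s}-O(Xp^{-s}).
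\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m_z$ be the order of $\rho$ at $z$. On \eqref{eq:circle} we have $|\nu-z|\le\max(p^{-s},|n-z|)$. Equality holds outside at most one residue disc, and everywhere if $z\in\QQ$, as it is for the poles. With $\lambda(y)=\max(0,\log(p^{-s}/|y|))$ it follows that
\[
 \log|\rho(n)|=\log\|\rho\|_{n,s}-\sum_zm_z\,\lambda(n-z).
\]
For a nonzero integer $y$, the number $\lambda(y)/\log p$ counts the exponents $v>s$ with $p^v\mid y$.

(i) A pole $-j/e_i$ contributes at most $(N+1)\lambda(j+e_in)$, and $j+e_in$ is a nonzero integer of size $O(L+X)$. For given $i$ and $v$, at most $L/p^v+1$ values of $j$ make it divisible by $p^v$. Sum over the $O(\log(L+X))$ possible values of $v>s$.

(ii) For each zero $z$ choose an integer $n_z\in[X,2X]$ nearest to $z$, and remove it from $Z$. At least half of $Z$ remains. For the other integers $n\in[X,2X]$ we have $|n-z|\ge|n-n_z|$. Hence
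\[
 \sum_{n\ne n_z}\lambda(n-z)\le\log p\sum_{v>s}\frac X{p^v}\le Xp^{-s}\log p .
\]
Now sum over the zeros and average over the remaining elements of $Z$.
\end{proof}

\begin{proposition}\label{prop:onestep}
Let $f=\sum a_nx^n$ be admissible with $r=R(f)<1$. There is $M_0\ge1$ with the following property. If $R(f_{\ell,M_0})=r$, then for every $\epsilon>0$ the set
\[
 Z=\{n\ge0:\ n\equiv\ell\ (\mathrm{mod}\ M_0),\ \ |a_n|r^n\le e^{-\epsilon n}\}
\]
has density zero.
\end{proposition}

\begin{proof}
Rescale as in Section~\ref{sec:curve}, so that $r$ becomes $1$. Put $\omega_J=f_J\,dx/x\in\Omega_J$. Then
\begin{equation}\label{eq:approx}
 |a_n-a_n(\omega_J)|\le Ce^{-2cJ}\qquad(n\ge0).
\end{equation}

\emph{Step 1: the shifts of $f$ as analytic vectors.} Fix $s_0\ge1$ with $p^{1/p^{s_0}}\le e^{c/2}$. For $m\in\ZZ$ put $h_{m,J}=V_{x^{-m}\omega_J}$. Choose an integer $e_*\ge1$ with $-e_*\le e_i\le e_*$ for all $i$. If $Y\ge1$ is an integer and $-Y\le m\le Y$, then $x^{-m}\omega_J\in\Omega_{J+e_*Y}$. Apply Proposition~\ref{prop:reduce}(ii) to the differences $x^{-m}(\omega_{J+1}-\omega_J)$. We find that $h_{m,J}(\nu)$ tends to a limit $h_m(\nu)$ as $J\to\infty$, and that
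\begin{equation}\label{eq:hbounds}
 \max\Bigl(|h_{m,J}(\nu)|,\ e^{cJ}|h_m(\nu)-h_{m,J}(\nu)|\Bigr)\le CY\,d(\nu)^{-1}p^{e_*Y/p^s}
\end{equation}
whenever $s\ge s_0$ and $0<d(\nu)\le p^{-s}$.

Fix a class $\ell_0$ modulo $p^{s_0}$. For $s\ge s_0$ the set
\[
 U_s=\{\nu\in\CC_p:\ |\nu-\ell_0|\le p^{-s_0},\ d(\nu)\ge p^{-s}\}
\]
has the form considered in (F1). Let $\mathcal B$ be the ring of functions on $\bigcup_sU_s$ that are, on each $U_s$, uniform limits of rational functions without poles there. By (F1), a nonzero $\Lambda\in\mathcal B$ has finitely many zeros on each $U_s$. So $\mathcal B$ is an integral domain, and
\begin{equation}\label{eq:positive}
 \|\Lambda\|_{n,s}>0\qquad\bigl(n\equiv\ell_0\ (\mathrm{mod}\ p^{s_0}),\ s\ge s_0\bigr).
\end{equation}
We have $h_m\in\mathcal B^N$ by \eqref{eq:hbounds}. For $S\subset\ZZ$ let $W(S)$ be the span of the $h_m$, $m\in S$, over the fraction field of $\mathcal B$. If $p^{s_0}\mid M$, then $\nu\mapsto\nu+M$ is an automorphism of $\mathcal B$, and $h_{m+M}(\nu)=T_M(\nu)h_m(\nu+M)$. Hence
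\begin{equation}\label{eq:shift}
 \dim W(S+M)=\dim W(S)\le N .
\end{equation}
Choose a positive multiple $M_0$ of $p^{s_0}$ for which $\dim W(M_0\ZZ)$ is least. Then
\begin{equation}\label{eq:stable}
 W(M\ZZ)=W(M_0\ZZ)\qquad\text{for every positive multiple $M$ of $M_0$.}
\end{equation}
Every positive multiple of $M_0$ has the same property. So one $M_0$ serves all classes $\ell_0$.

\emph{Step 2: a finite set of shifts spans the rest.} Let $\ell\equiv\ell_0\pmod{p^{s_0}}$, and suppose that $Z$ has positive upper density. Consider the finite sets $S\subset M_0\ZZ_{\ge0}$ with $0\in S$ for which
\[
 Z_S=\{n:\ n+S\subset Z\}
\]
has positive upper density. Choose one with $\dim W(S)$ as large as possible. Infinitely many translates of $Z_S$ cannot have pairwise intersections of density zero. So for some positive multiple $M$ of $M_0$ the set $Z_S\cap(Z_S-M)=Z_{S\cup(S+M)}$ has positive upper density. By maximality, $W(S\cup(S+M))$ has the same dimension as $W(S)$. By \eqref{eq:shift}, it follows that $W(S+jM)=W(S+(j+1)M)$ for all $j\in\ZZ$. Thus $W(S)$ contains $W(M\ZZ)$, which is $W(M_0\ZZ)$ by \eqref{eq:stable}.

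Choose a basis $h_{m_1},\dots,h_{m_k}$ of $W(S)$ with $m_i\in S$, and a nonzero $k\times k$ minor $\Lambda$ of the matrix with these columns. If $k=0$, put $\Lambda=1$. Cramer's rule gives
\begin{equation}\label{eq:cramer}
 \Lambda\,h_m=\sum_{i=1}^k\Lambda_{m,i}\,h_{m_i}\qquad(m\in M_0\ZZ),
\end{equation}
where $\Lambda_{m,i}$ is the same minor with $h_m$ in place of $h_{m_i}$.

\emph{Step 3: evaluation at an integer.} There is $\delta>0$ such that $Z_S\cap[X,2X]$ has at least $\delta X$ elements for arbitrarily large $X$. We consider only these $X$. A tilde will indicate that every $h_m$ has been replaced by $h_{m,J}$. For large $J$ the rational function $b\widetilde\Lambda$ is nonzero, and by Proposition~\ref{prop:reduce}(i) it has at most $C_1J$ zeros. Put
\[
 J=\lfloor\gamma X\rfloor,\qquad\gamma=\min\bigl(1/2,\ \delta/(2C_1)\bigr).
\]
Let $C_0\ge1$ be arbitrary, and let $m$ range over the multiples of $M_0$ in $[0,2C_0X]$. The forms $x^{-m}\omega_J$ then have type $(J,L)$ with $L=O(X)$.

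Fix $s\ge s_0$, to be chosen last. We write $\Upsilon$ for any quantity $\exp(CXp^{-s})$ in which $C$ may depend on all the earlier choices but not on $s$, $X$ or $m$. The following estimates hold when $X$ is large in terms of $s$. Put
\[
 E_m=\widetilde\Lambda\,h_{m,J}-\sum_{i=1}^k\widetilde\Lambda_{m,i}\,h_{m_i,J}.
\]
By \eqref{eq:hbounds} and \eqref{eq:cramer}, for all $n\equiv\ell_0\pmod{p^{s_0}}$,
\[
 \|\widetilde\Lambda_{m,i}\|_{n,s}\le\Upsilon,\qquad\|E_m\|_{n,s}\le\Upsilon e^{-cJ}.
\]
By \eqref{eq:hbounds} and \eqref{eq:positive}, $\|b\widetilde\Lambda\|_{n,s}$ is bounded below by a positive number independent of $X$ and $n$. All these rational functions become polynomials after multiplication by $Q_{J,L}^{N+1}$. Lemma~\ref{lem:transfer} therefore gives one integer $n\in Z_S\cap[X,2X]$ such that, for all $m$ in our range,
\[
 |b(n)\widetilde\Lambda(n)|\ge\Upsilon^{-1},\qquad|\widetilde\Lambda_{m,i}(n)|\le\Upsilon,\qquad|E_m(n)|\le\Upsilon e^{-cJ}.
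\]
Take the scalar product of $E_m(n)$ with $y_n$. Proposition~\ref{prop:reduce}(i) gives
\[
 b(n)\widetilde\Lambda(n)\,a_{n+m}(\omega_J)=b(n)\sum_{i=1}^k\widetilde\Lambda_{m,i}(n)\,a_{n+m_i}(\omega_J)+E_m(n)\cdot y_n .
\]
Since $n+m_i\in Z$, we conclude from \eqref{eq:approx} that
\[
 |a_{n+m}|\le\Upsilon\bigl(e^{-cJ}+e^{-\epsilon X}\bigr).
\]
Choose $s$ so large that the right side tends to zero as $X\to\infty$. Then, along a sequence of integers $n\to\infty$, all coefficients of $f_{\ell,M_0}$ with indices in $[n,C_0n]$ tend to zero uniformly. As $C_0$ was arbitrary, this contradicts Lemma~\ref{lem:boundary}(ii) for $f_{\ell,M_0}$.
\end{proof}

\begin{theorem}\label{thm:padic}
Let $f=\sum a_nx^n$ be admissible. There is $M\ge1$ such that for each $\ell$ either $R(f_{\ell,M})\ge1$, or
\begin{equation}\label{eq:limit}
 |a_n|^{1/n}\longrightarrow\frac1{R(f_{\ell,M})}>1
\end{equation}
as $n\to\infty$ in the class $\ell$ modulo $M$, outside a set of density zero. Every multiple of $M$ has the same property.
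\end{theorem}

\begin{proof}
Both alternatives pass to smaller residue classes, which proves the last assertion. Suppose that $r=R(f)<1$, and apply Proposition~\ref{prop:onestep}. On a class with $R(f_{\ell,M_0})=r$ the numbers $|a_n|r^n$ are bounded. For each $\epsilon>0$ they exceed $e^{-\epsilon n}$ outside a set of density zero. Letting $\epsilon$ tend to zero slowly gives \eqref{eq:limit}. For every class with $r<R(f_{\ell,M_0})<1$, repeat the argument with $f_{\ell,M_0}$ in place of $f$, and pass to a common refinement of the moduli. All series that arise have the form $f_{\ell',M'}$, and the radii of the undecided classes increase strictly at each stage. By Lemma~\ref{lem:finiteradii} the process ends.
\end{proof}

\section{Noncongruence modular forms}\label{sec:noncongruence}

We treat integral and half-integral weights together, and allow poles at the cusps. In this section a \emph{modular form} of weight $\kappa\in\frac12\ZZ$ is a holomorphic function $f$ on the upper half plane such that $f/\eta^{2\kappa}$ is invariant under a subgroup $\Gamma$ of finite index in $\SL_2(\ZZ)$ and meromorphic at the cusps. It is a \emph{congruence form} if $\Gamma$ can be chosen to be a congruence subgroup. For integral weight these are the usual notions, since $\eta^2$ is modular on $\Gamma(12)$.

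For rational $\alpha$, the translation $\tau\mapsto\tau+\alpha$ commensurates $\SL_2(\ZZ)$, and $\eta(\tau+\alpha)/\eta(\tau)$ is modular on a congruence subgroup. So this translation preserves both classes of forms. By \eqref{eq:section}, if $f=\sum a_nx^n$ is a modular form with $x=q^{1/N}$, then so is every $f_{\ell,M}$.

\begin{theorem}\label{thm:main}
Let $f=\sum a_nq^{n/N}$ be a modular form. There is $M\ge1$ such that for each $\ell$ at least one of the following holds.
\begin{enumerate}
\item The series $f_{\ell,M}$ is a congruence form, possibly zero.
\item The integers $n\ge0$ with $n\equiv\ell\pmod M$ and $a_n=0$ have density zero.
\end{enumerate}
If the $a_n$ are algebraic and \textup{(i)} fails, there are a $p$-adic absolute value on $\overline\QQ$ and a rational power $\lambda>1$ of $p$ such that $|a_n|^{1/n}\to\lambda$ in the class $\ell$, outside a set of density zero.
\end{theorem}

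\begin{proof}
Suppose first that the $a_n$ are algebraic. The function $f^{24}/\Delta^{2\kappa}$, where $\Delta=\eta^{24}$, is integral over $\CC[j]$. Apply to its monic equation a $\overline\QQ$-linear map $\CC\to\overline\QQ$ that fixes $1$. This shows that
\begin{equation}\label{eq:integral}
 f\ \text{is integral over}\ \overline\QQ[j,\Delta,\Delta^{-1}]\subset\overline\QQ\otimes\ZZ((x)).
\end{equation}
By Eisenstein's theorem, as in \cite{ASD}, the $a_n$ lie in a number field, and there is a positive integer $D$ such that $D^na_n$ is an algebraic integer for all $n\ge1$. By \eqref{eq:integral}, a suitable multiple $x^mf$ is admissible at every finite place of this field. The factor $x^m$ changes neither radii nor limits such as \eqref{eq:limit}.

Apply Theorem~\ref{thm:padic} at the finitely many places dividing $D$, and let $M$ be a common multiple of the moduli. Fix $\ell$. If $R(f_{\ell,M})<1$ at one of these places, then \eqref{eq:limit} and Lemma~\ref{lem:boundary}(iii) give the last assertion, and hence (ii).

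Otherwise $R(f_{\ell,M})\ge1$ at all of them. The modular form $f_{\ell,M}$ also satisfies \eqref{eq:integral}. So, after multiplication by a power of $x$, it has a monic equation whose coefficients are power series bounded at each of these places. Letting $\rho\uparrow1$ in \eqref{eq:bounded} shows that the coefficients of $f_{\ell,M}$ are bounded there too. At all other finite places the coefficients of positive index are integral. Hence $f_{\ell,M}$ has bounded denominators, and so has $f_{\ell,M}/\eta^{2\kappa}$. Multiply this quotient by a power of $\Delta$ and apply (F3). We obtain (i).

Now let the coefficients be arbitrary. The modular curve of $\Gamma$ is a cover of the $j$-line branched only over $0$, $1728$ and $\infty$, so it is defined over $\overline\QQ$. Its ring of functions regular outside the cusps is therefore spanned by functions with algebraic Fourier coefficients. So we can write $f=\sum_i\gamma_if^{(i)}$, a finite sum in which the $f^{(i)}$ are modular forms with algebraic coefficients and the $\gamma_i\in\CC$ are linearly independent over $\overline\QQ$. A coefficient of $f$ vanishes only if the corresponding coefficient of every $f^{(i)}$ does. In particular the $f^{(i)}$ are series in $q^{1/N}$. Take a common modulus $M$ for them. If every $f^{(i)}$ satisfies (i) on a class, so does $f$. If one of them satisfies (ii), so does $f$.
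\end{proof}

\begin{corollary}\label{cor:lacunary}
Let $f$ be a modular form.
\begin{enumerate}
\item If $f$ is not a congruence form, then its nonzero coefficients have density one in some residue class. In particular, every lacunary modular form is a congruence form.
\item If $f$ is a cusp form orthogonal, for the Petersson product, to all congruence cusp forms of its weight, then $\cZ(f)$ is the union of finitely many residue classes and a set of density zero.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) A finite sum of congruence forms of the same weight is a congruence form. So alternative (i) of the theorem fails for some class.

(ii) The Petersson product, normalized by the covolume, is invariant under rational translations, and these permute the congruence cusp forms. Hence every $f_{\ell,M}$ is orthogonal to all congruence cusp forms. If it is one of them, it is zero.
\end{proof}

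\section{Further remarks and open questions}\label{sec:questions}

For a power series $F$ converging in the complex unit disc, put $G_F(v)=e^{-v}F(e^{-v})$ for $v>0$ and $G_F(v)=0$ for $v\le0$. The interlacing theorem of \cite{Rag} rests on the fact that $G_F$ is a P\'olya frequency function for $F=\Phi^3$. Our results restrict the other choices of $F$.

\begin{proposition}\label{prop:PF}
Let $k>0$ be real. Then $G_{\Phi^k}$ is a P\'olya frequency function if and only if $k=3$. If $F(q^{1/N})$ is a modular form in the sense of Section~\textup{\ref{sec:noncongruence}} and $G_F$ is a P\'olya frequency function, then this form is a congruence form.
\end{proposition}

\begin{proof}
We follow the proof of \cite[Proposition~9.2]{Rag}. Write $F=\sum a_nx^n$. Termwise integration over $v>1$ continues the Laplace transform of $G_F$ meromorphically, with a pole at $-n-1$ whenever $a_n\ne0$. For a P\'olya frequency function supported on a half line, the poles $s_j$ satisfy $\sum1/|s_j|<\infty$ \cite{Sch51}. Hence $\sum_{a_n\ne0}1/(n+1)<\infty$, and $F$ is lacunary. Corollary~\ref{cor:lacunary} gives the second assertion. For $F=\Phi^k$, Theorem~\ref{thm:finite} forces $k$ to be an integer, and the integral case is the cited proposition.
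\end{proof}

\begin{remark}
Alternative (i) of Theorem~\ref{thm:main} cannot be omitted for noncongruence $f$. Indeed, a noncongruence form supported on one residue class can be added to any congruence form of the same weight. On the other hand, Theorem~\ref{thm:finite} gives finiteness of the whole zero set for the forms $h(\tau)\bigl(\eta(\tau)/\eta(N\tau)\bigr)^k$. Here $N\ge2$, $k\in\QQ\setminus\ZZ$, and $h$ is a nonzero holomorphic form of integral weight on $\Gamma_1(N)$.
\end{remark}

\begin{conjecture}
The exceptional set in Theorem~\textup{\ref{thm:main}(ii)} can be taken to be finite, and the set $\cZ(f)$ in Theorem~\textup{\ref{thm:hecke}} is finite.
\end{conjecture}

Our proof of Theorem~\ref{thm:main} determines $a_n$ only up to an exponentially small relative error, and the vectors $h_m$ are defined only outside $\ZZ_p$. For this reason Skolem's argument does not apply directly, and we obtain density zero in place of finiteness.

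\section*{Statements and Declarations}
\noindent\textbf{Data availability.} No data or machine computations enter the proofs.

\begin{thebibliography}{99}\small
\bibitem{ASD} A. O. L. Atkin and H. P. F. Swinnerton-Dyer, Modular forms on noncongruence subgroups, \emph{Proc. Sympos. Pure Math.} 19 (1971), 1--25.
\bibitem{BBY} J. P. Bell, S. N. Burris and K. Yeats, On the set of zero coefficients of a function satisfying a linear differential equation, \emph{Math. Proc. Cambridge Philos. Soc.} 153 (2012), 235--247.
\bibitem{BGT} J. P. Bell, D. Ghioca and T. J. Tucker, The dynamical Mordell--Lang problem for Noetherian spaces, \emph{Funct. Approx. Comment. Math.} 53 (2015), 313--328.
\bibitem{Bez} J.-P. B\'ezivin, Une g\'en\'eralisation du th\'eor\`eme de Skolem--Mahler--Lech, \emph{Quart. J. Math. Oxford} 40 (1989), 133--138.
\bibitem{BDR} S. Bosch, B. Dwork and P. Robba, Un th\'eor\`eme de prolongement pour les fonctions analytiques, \emph{Math. Ann.} 252 (1980), 165--173.
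\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, The unbounded denominators conjecture, \emph{J. Amer. Math. Soc.} 38 (2025), 627--702.
\bibitem{DworkB} B. Dwork, On the Boyarsky principle, \emph{Amer. J. Math.} 105 (1983), 115--156.
\bibitem{FvdP} J. Fresnel and M. van der Put, \emph{Rigid Analytic Geometry and Its Applications}, Birkh\"auser, 2004.
\bibitem{HLN} B. Heim, F. Luca and M. Neuhauser, On cyclotomic factors of polynomials related to modular forms, \emph{Ramanujan J.} 48 (2019), 445--458.
\bibitem{HN} B. Heim and M. Neuhauser, On the growth and zeros of polynomials attached to arithmetic functions, arXiv:2101.04654.
\bibitem{HNW} B. Heim, M. Neuhauser and A. Weisse, Records on the vanishing of Fourier coefficients of powers of the Dedekind eta function, \emph{Res. Number Theory} 4 (2018), article 32.
\bibitem{KKP} M. Knopp, W. Kohnen and W. Pribitkin, On the signs of Fourier coefficients of cusp forms, \emph{Ramanujan J.} 7 (2003), 269--277.
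\bibitem{Kuh} F.-V. Kuhlmann, Elimination of ramification I: the generalized stability theorem, \emph{Trans. Amer. Math. Soc.} 362 (2010), 5697--5727.
\bibitem{Lech} C. Lech, A note on recurring series, \emph{Ark. Mat.} 2 (1953), 417--421.
\bibitem{Lehmer} D. H. Lehmer, The vanishing of Ramanujan's function $\tau(n)$, \emph{Duke Math. J.} 14 (1947), 429--433.
\bibitem{Lehner} J. Lehner, Note on the Schwarz triangle functions, \emph{Pacific J. Math.} 4 (1954), 243--249.
\bibitem{LS} F. Loeser and C. Sabbah, \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes, \emph{Comment. Math. Helv.} 66 (1991), 458--503.
\bibitem{Met} C. Methfessel, On the zeros of recurrence sequences with non-constant coefficients, \emph{Arch. Math.} 74 (2000), 201--206.
\bibitem{MW} P. Monsky and G. Washnitzer, Formal cohomology I, \emph{Ann. of Math.} 88 (1968), 181--217.
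\bibitem{MS} H. Movasati and K. M. Shokri, Automorphic forms for triangle groups: integrality properties, \emph{J. Number Theory} 145 (2014), 67--78.
\bibitem{Rag} K. Srinivasa Raghava, Dedekind eta powers and interlacing in Lambert series quotients, arXiv:2609.22346.
\bibitem{Raleigh} J. Raleigh, On the Fourier coefficients of triangle functions, \emph{Acta Arith.} 8 (1962), 107--111.
\bibitem{Sch51} I. J. Schoenberg, On P\'olya frequency functions I, \emph{J. Analyse Math.} 1 (1951), 331--374.
\bibitem{Serre81} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, \emph{Publ. Math. IH\'ES} 54 (1981), 123--201.
\bibitem{Serre85} J.-P. Serre, Sur la lacunarit\'e des puissances de $\eta$, \emph{Glasgow Math. J.} 27 (1985), 203--221.
\bibitem{Tem} M. Temkin, Stable modification of relative curves, \emph{J. Algebraic Geom.} 19 (2010), 603--677.
\bibitem{TZ} J. Thorner and A. Zaman, A Chebotarev variant of the Brun--Titchmarsh theorem and bounds for the Lang--Trotter conjectures, arXiv:1606.09238.
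\end{thebibliography}
\end{document}
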